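# The secrecy capacity of the wiretap channel with feedback is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Günlü, Bloch, Schaefer and Yener determined the secrecy–distortion region of secure integrated sensing and communication (ISAC) for degraded and reversely degraded channels. The general case contains an open problem of Ahlswede and Cai: find the secrecy capacity of a discrete memoryless wiretap channel with noiseless feedback. We prove that neither problem has a computable answer. From any Turing machine we construct a finite channel whose secrecy capacity equals its ordinary capacity if the machine halts, and is at least one bit smaller otherwise. In particular, no single-letter or finite-letter formula with computable cardinality bounds exists. The same construction shows that capacity regions are uncomputable for three-user interference channels without feedback and two-user interference channels with feedback.

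## 1. Background and results

A wiretap channel $W(y,z|x)$ has finite alphabets and is used memorylessly. Alice's input at time $t$ depends on a uniform message $M$, her private randomness, and Bob's past outputs $Y^{t-1}$. Eve sees $Z^n$. The secrecy capacity $C_{\rm sf}(W)$ is the supremum of the rates at which Bob's error probability and $I(M;Z^n)$ can both tend to zero. It is at most Bob's ordinary capacity $C(W)$.

### Previous results

Without feedback, the secrecy capacity has a single-letter formula [2, 3]. With feedback, the standard general bounds are

$$\max_{P_{VX}}\min\{[I(V;Y)-I(V;Z)]^++H(Y|V,Z),\ I(V;Y)\}\le C_{\rm sf}\le\max_{P_X}\min\{H(Y|Z),\ I(X;Y)\}.$$

Ahlswede and Cai [4] proved the lower bound, showed it tight for degraded and reversely degraded channels, and conjectured that it is always tight. Further schemes and special cases appear in [5, 6, 7].

The secure ISAC model [1] adds i.i.d. states $(S_1,S_2)$. Bob sees $(Y_1,S_1)$ and Eve sees $(Y_2,S_2)$. Alice receives $(Y_1,Y_2)$ as feedback and also estimates the states. The inner and outer bounds of [1] match in the two degraded cases. See [8] for a 2026 survey.

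Uncomputability of capacity was known for channels with memory [9, 10]. Undecidability was known for exact solvability of network coding problems with unboundedly many nodes [11]. For small memoryless networks, particular formulas have been refuted: Han–Kobayashi in [12] and Marton in [13]. Those results leave open whether some better formula works.

### New results

**Theorem 1.** There is an algorithm that, given a Turing machine $\mathcal M$ and an integer $g\ge1$, outputs a finite wiretap channel $W$ with rational transition probabilities, together with the rational number $C(W)$, such that:

* if $\mathcal M$ halts, then $C_{\rm sf}(W)=C(W)$, and deterministic encoders suffice;
* otherwise $C_{\rm sf}(W)\le C(W)-g$, even if only $I(M;Z^n)=o(n)$ is required.

**Theorem 2.** The same dichotomy holds for the largest secret rate in the secure ISAC model of [1] with perfect output feedback, under either full or partial secrecy. Hence no algorithm approximates either secrecy–distortion region to within any fixed number of bits.

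**Theorem 3.** No algorithm, given a rational discrete memoryless channel and $\varepsilon>0$, approximates its capacity region to within $\varepsilon$, for either of the following classes:

* (a) three-user interference channels without feedback;
* (b) two-user interference channels in which each transmitter has feedback from its own receiver.

To my knowledge, these are the first uncomputability results for vanishing-error capacities of classical, finite, memoryless channels with a fixed number of terminals.

Theorem 1 has three immediate consequences.

1. **No formula.** Consider any expression built from maxima and minima of rational combinations of entropies, over auxiliary channels with computably bounded alphabets and a computably bounded number of channel uses. It can be approximated by grid search, so it cannot equal $C_{\rm sf}$. Its error is in fact unbounded.
2. **No complete converse method.** For any algorithm that lists valid upper bounds on $C_{\rm sf}$, there is a channel with $C_{\rm sf}\le C-1$ for which it never lists a number below $C$. Otherwise the non-halting machines could be enumerated.
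3. **Unprovability.** If ZFC is consistent, there is a channel with $C_{\rm sf}\le C-1$ for which ZFC cannot prove $C_{\rm sf}<C$. Take $\mathcal M$ to search for a contradiction in ZFC.

### Idea of the proof

We build a channel on which Alice, to reach full rate, must expose two uniform arrays $A$ and $X$ to Eve. She is free to choose how they are coupled. We show that any coupling with nearly minimal leakage essentially copies the bits of $A$ into $X$ in permuted order. The leakage then counts short cycles formed by these permutations. Optimizing such counts is undecidable, by the work of Bowen, Chapman, Lubotzky and Vidick on the Aldous–Lyons conjecture [15, 16]. That theorem is the only deep result we use.

## 2. Tools and the leakage problem

Logarithms are binary, and $h$ is the binary entropy function. We use $h(u)\le2\sqrt{u(1-u)}$. A binary vector of length $n$ and expected weight at most $un$, where $u\le1/2$, has entropy at most $nh(u)$. *Entropies of partially erased data are always conditional on the erasure patterns.*

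**Subgroup tests.** A subgroup test specifies finitely many words in a finitely generated free group, and a rational payoff in $[0,1]$ for each subset of those words. Let $\sigma$ be an action of the group on $[n]$. Its value $\operatorname{val}(\sigma)$ is the average, over $i\in[n]$, of the payoff of the set of specified words that fix $i$. The sofic value, $\operatorname{val}$, is the supremum over all $n$ and $\sigma$.

**Theorem A** ([15, Section 7], using [16]). From $\mathcal M$ one can compute a subgroup test and a rational $\lambda\in(0,1]$ such that $\operatorname{val}=1$ if $\mathcal M$ halts, and $\operatorname{val}\le1-\lambda$ otherwise.

**Shearer's inequality.** Suppose a random set $S$ is independent of $(V,Y)$ and contains each coordinate of $V$ with probability $p$. The chain rule gives

$$H(V_S|Y)\ge pH(V|Y).\tag{1}$$

**Marton's inequality** [17]. A random vector in $\mathbb F_2^d$ with entropy at least $d-\tau$ can be coupled to a uniform vector at expected Hamming distance at most $\sqrt{d\tau(\ln 2)/2}$.

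**Leakage channels.** A leakage channel $T$ has input $(a,x)\in\mathbb F_2^m\times\mathbb F_2^m$ and a finite list of *items*. Each item is a linear form in $a$ alone or in $x$ alone. The channel outputs a random subset of the list, called the *pattern*, and the values of the items in that subset. The pattern has a rational law and is independent of the input. Its $a$-part and $x$-part are independent, and its expected size $\bar r$ is at most $1/2$.

For random arrays $A,X\in\mathbb F_2^{m\times n}$, let $E$ be the output of $n$ independent uses of $T$. Define

$$\Lambda(A,X)=I(A,X;E)=H(E\mid\text{patterns}).$$

A *coupling* is a pair $(A,X)$ in which each array is uniform. Write $A_e,X_e$ for the $e$-th rows. Permutations $\pi=(\pi_1,\dots,\pi_m)$ of $[n]$ define the *permutation coupling* $X_{e,j}=A_{e,\pi_e(j)}$. Its leakage is denoted $\Lambda(\pi)$.

**Theorem 4.** From $\mathcal M$ one can compute a leakage channel with $m\ge2$, and rationals $\ell\le1/2$ and $\Gamma\in(0,1/4]$, such that:

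* if $\mathcal M$ halts, some permutation coupling, of some length $n$, has $\Lambda(\pi)\le n(\ell-\Gamma)$;
* otherwise, for every $n$, every pair with $H(A),H(X)\ge n(m-\Gamma)$ has $\Lambda(A,X)\ge n(\ell+\Gamma)$.

Sections 3–6 prove Theorem 4. Sections 7 and 8 deduce Theorems 1–3.

## 3. From subgroup tests to wirings

A *wiring* has wires $1,\dots,m$, partitioned into *columns*, and two families of sets of wires.

* **Anchors** $K$ are pairwise disjoint and carry signs $s_K=\pm1$. Each has at least two wires, and at most one in any column. No anchor's set of columns is contained in that of another anchor.
* **Probes** $P$ carry rational weights $w_P>0$. Each probe is assigned to an anchor $K$, is disjoint from $K$, and consists of one wire from each column that meets $K$. Put $s_P=s_K$. For $e\in P$, let $\bar e$ be the wire of $K$ in the column of $e$.

Given $\pi$, a probe $P$ *passes at* $j\in[n]$ if $\pi_{\bar e}^{-1}\pi_e(j)$ is the same for all $e\in P$. Let $f_P$ be the fraction of $j$ at which it passes, and put

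$$\operatorname{sc}(\pi)=\sum_Ps_Pw_Pf_P,\qquad v=\sup_{n,\pi}\operatorname{sc}(\pi).$$

**Lemma 5.** From a subgroup test one can compute a wiring and a rational $v_0$ such that $v=v_0+\operatorname{val}$.

*Proof.* Expand the payoff as a multilinear polynomial in the indicators of the words. This gives

$$\operatorname{val}(\sigma)=b_0+\sum_{\mathcal L}b_{\mathcal L}\operatorname{fix}_\sigma(\mathcal L),$$

where $\operatorname{fix}_\sigma(\mathcal L)$ is the fraction of points fixed by all words in $\mathcal L$. We may assume that each $\mathcal L$ contains the empty word and at least one other word, and that $b_{\mathcal L}\ne0$.

Form a graph with a base vertex $o$ and one oriented triangle through $o$ for each generator. Attach a pendant vertex $t_{\mathcal L,w}$ to $o$ for each $\mathcal L$ and each $w\in\mathcal L$. The vertices of this graph index the columns. For each edge create two wires, one in each end column. They form an anchor of sign $+1$.

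For each $\mathcal L$, create two trees whose nodes are new wires. Both trees have their root in column $o$ and one branch for each $w\in\mathcal L$.

* In the *long tree*, the branch follows the closed walk spelled by $w$, with letters read in the order in which they act. It then steps to $t_{\mathcal L,w}$.
* In the *short tree*, the branch steps directly to $t_{\mathcal L,w}$.

Each tree edge is a probe of weight $w_*=1+\sum|b_{\mathcal L}|$, assigned to the anchor of the corresponding graph edge. The leaves of the short tree form an anchor with the sign of $b_{\mathcal L}$. The leaves of the long tree form a probe $P_{\mathcal L}$ for that anchor, of weight $|b_{\mathcal L}|$. No two pendant vertices are adjacent, so this is a wiring.

Fix $\pi$. An edge anchor $\{\bar e,\bar e'\}$ defines a transport $\tau=\pi_{\bar e'}\pi_{\bar e}^{-1}$ along its edge. A tree edge $\{e,e'\}$ above it passes at $j$ exactly when $\pi_{e'}(j)=\tau\pi_e(j)$. Composing transports around the triangles defines an action $\sigma$. Let $\phi$ be the sum of $1-f_P$ over all tree edges.

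Fix $\mathcal L$, with long root $r$ and short root $r'$. Take $j$ uniform and put $i=\pi_r(j)$. For the long leaf $e$ belonging to $w$, put $j_w=\pi_{\bar e}^{-1}\pi_e(j)$. Each of $i$ and $j_w$ is uniform. Except with probability at most $\phi$, all long edges pass at $j$ and, for each $w$, the short edge for $w$ passes at $j_w$. In that event $\pi_{r'}(j_w)=\sigma(w)i$ for every $w$. So the $j_w$ coincide exactly when all of $\mathcal L$ fixes $i$. Thus

$$|f_{P_{\mathcal L}}-\operatorname{fix}_\sigma(\mathcal L)|\le\phi .$$

Put $v_0=w_*\cdot\#\{\text{tree edges}\}-b_0$. Since $w_*\ge\sum|b_{\mathcal L}|$, we obtain $\operatorname{sc}(\pi)\le v_0+\operatorname{val}(\sigma)$.

Conversely, every $\sigma$ arises from some choice of transports. Propagating permutations from the roots then makes $\phi=0$, which gives equality. ∎

## 4. The leakage channel

Fix a wiring, and set

$$p_1=\frac1{16},\qquad p_{e+1}=\frac{p_e^2}{64},\qquad\theta=\frac{p_m^2}{32m}.$$

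The *base channel* has the following items.

| Kind | Item | Probability of being revealed |
|---|---|---|
| main | $a_e$, for each wire $e$ | $p_e$ |
| main | $x_e$, for each wire $e$ | $p_e$ |
| auxiliary | $\sum_{e\in c}a_e$, for each column $c$ | $\theta$ |
| auxiliary | a second copy of $x_e$, for each wire $e$ | $\theta$ |

The expected number of revealed items is less than $1/4$.

Let $\xi_e$ indicate that the second copy of $x_e$ is revealed. All indicators are independent, except that within an anchor $K$,

$$\Pr[\xi_K=b]=\theta^{|b|}(1-\theta)^{|K|-|b|}+s_K\theta^m(-1)^{|K|-|b|}.$$

This is a probability distribution. For any functions $F_e$,

$$\mathbb E\prod_{e\in K}F_e(\xi_e)=\prod_{e\in K}\mathbb EF_e(\xi_e)+s_K\theta^m\prod_{e\in K}\big(F_e(1)-F_e(0)\big).\tag{2}$$

In particular, the indicators in any proper subset of $K$ are independent. So are all the indicators belonging to one column.

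Consider a permutation coupling, with base output $E_0$. The *cell* $(c,i)$ consists of the bits $A_{e,i}$ with $e\in c$. Each revealed item involves only one cell. Within a cell, the bits are seen directly and independently, with probabilities

$$q_e=1-(1-p_e)^2(1-\theta).$$

Hence, for every $\pi$, we have $H(E_0)=nh_0$, where

$$h_0=\sum_eq_e+\theta\sum_c\Big(1-\prod_{e\in c}q_e\Big).$$

Given $E_0$, the cells are independent, and each is uniform on an affine space. The bits of a probe parity $\sum_{e\in P}X_{e,j}$ lie in distinct cells. The parity is therefore determined by $E_0$ if all its bits are, and is uniform otherwise.

A bit is determined exactly when it is seen directly, or when its cell's parity and all the other bits of its cell are seen. Take $e\in P$ in column $c$. The cell of $X_{e,j}$ contains one bit on the anchor wire $\bar e$, and that bit appears in $X$ at time $\pi_{\bar e}^{-1}\pi_e(j)$. Changing $\xi_{\bar e}$ at that time from $0$ to $1$ raises the probability that $X_{e,j}$ is determined by

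$$(1-q_e)\,\theta\,(1-p_{\bar e})^2\prod_{e'\in c\setminus\{e,\bar e\}}q_{e'}>0 .$$

Every other anchor has a wire outside the columns of $P$. So all the remaining indicators of these cells are independent of one another and of the $\xi_{\bar e}$. The $\xi_{\bar e}$ are themselves independent unless their times all coincide, that is, unless $P$ passes at $j$. By (2),

$$\Pr\Big[\sum_{e\in P}X_{e,j}\text{ is determined}\Big]=\alpha_P+s_P\beta_P\mathbf 1\{P\text{ passes at }j\},\tag{3}$$

where $\alpha_P$ and $\beta_P>0$ are computable rationals that do not depend on $n$, $\pi$ or $j$.

Put

$$u_P=\frac{w_P}{\beta_P},\qquad \bar u=1+\sum_Pu_P,\qquad u_0=\sum_Pu_P(1-\alpha_P).$$

For rational $0\le\eta\le1/(8\bar u)$, define $T_\eta$ by adding to the base channel one item $\sum_{e\in P}x_e$ for each probe. It is revealed independently with probability $\eta u_P$. Then $T_\eta$ is a leakage channel. Denote its leakage by $\Lambda_\eta$.

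**Lemma 6.** For every $\pi$, we have $0\le u_0-\operatorname{sc}(\pi)\le\bar u$ and

$$-m\bar u^2\eta^2\le\frac{\Lambda_\eta(\pi)}n-h_0-\eta\big(u_0-\operatorname{sc}(\pi)\big)\le0 .$$

*Proof.* By (3), the expected number of probe parities that are revealed and not determined by $E_0$ is $n\eta(u_0-\operatorname{sc}(\pi))$. This gives the first claim and the upper bound.

Those that share no cell with another revealed probe parity are independent uniform bits given $E_0$. A fixed parity shares a cell with at most $m$ parities of each probe. So the expected number discarded is at most $n\cdot\eta\bar u\cdot m\eta\bar u$. ∎

## 5. Nearly optimal couplings are permutations

We now consider arbitrary couplings. Call a subset of $[n]$ *$p$-random* if it contains each element independently with probability $p$.

**Lemma 7.** For any coupling, put $\Delta=\Lambda_0(A,X)/n-h_0$. Then $\Delta\ge0$. Moreover, for every wire $e$ and independent $p_e$-random sets $S,S'$,

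$$g_e:=p_e^2-\tfrac1nI(A_{e,S};X_{e,S'})\le\Delta/\theta .$$

*Proof.* Put $d_e=H(X_e|A_e)/n=H(A_e|X_e)/n$ and $D=\sum_ed_e$. For a set $\mathcal I$ of base items, let $H(\mathcal I)$ be the entropy of their values at all $n$ times. Let $r(\mathcal I)$ be their rank after the substitution $x=a$. Replacing $X_e$ by $A_e$ changes $H(\mathcal I)$ by at most $nd_e$, so

$$|H(\mathcal I)-nr(\mathcal I)|\le nD.\tag{4}$$

To *round* an item means to replace its $n$ erasures by a single one: with the item's reveal probability all $n$ values are shown, and otherwise none is. By (1), rounding does not increase an entropy, provided the item's pattern is independent of the other patterns involved.

*Step 1: the $d_e$ are small.* Order the columns, and let $\mathcal E_c$ be the set of all base items in columns before $c$. Round the main items, obtaining a random set $\mathcal I$. Expand the entropy of the auxiliary observations column by column. In the term for $c$, condition further on $\mathcal E_c$ and round the auxiliary items of $c$, obtaining a random set $\mathcal I_c$. This gives

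$$H(E_0)\ge\mathbb E\Big[H(\mathcal I)+\sum_cH(\mathcal I_c\mid\mathcal I,\mathcal E_c)\Big].\tag{5}$$

Rank is additive over columns. So if each entropy is replaced by $n$ times the corresponding rank, the right side becomes exactly $nh_0$. We bound the effect of this replacement.

By (4), the term for $c$ changes by at most $2nD$. It does not change when $\mathcal I_c$ is empty, and $\sum_c\Pr[\mathcal I_c\ne\emptyset]\le2m\theta$.

Let $f$ be the largest wire occurring in a nonempty $\mathcal I$. Then

$$H(\mathcal I)\ge nr(\mathcal I)-n\sum_{e<f}d_e .$$

To see this, keep one item per wire. Move the items on wires $e<f$ to the same side, $A$ or $X$, as the item kept on $f$, and use the uniformity of that side. A given wire $f$ occurs in $\mathcal I$ with probability at most $2p_f$.

Finally, $\mathcal I=\{a_e,x_e\}$ has probability at least $p_e^2/2$, and in that event $H(\mathcal I)=nr(\mathcal I)+nd_e$. Therefore

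$$\Delta\ge\sum_ed_e\Big(\frac{p_e^2}2-2\sum_{f>e}p_f-4m\theta\Big)\ge\frac14\sum_ep_e^2d_e .$$

So $\Delta\ge0$ and $D\le4\Delta/p_m^2$.

*Step 2: the $g_e$ are small.* By (1) and uniformity, $I(A_{e,S};X_{e,S'})\le p_eI(A_e;X_{e,S'})\le np_e^2$. Thus $g_e\ge0$.

Fix $e$. Start from $H(E_0)\ge\sum_cH(E_{0,c}|\mathcal E_c)$, where $E_{0,c}$ is the output on column $c$. Round every item except the two main items of $e$. With probability at least $1/2$, no rounded item in the column $c$ of $e$ is shown. In that event the term for $c$ is

$$H(A_{e,S},X_{e,S'}\mid\mathcal E_c)\ge n(2p_e-p_e^2+g_e)-nD .$$

Here we used $I(A_e,X_e;\mathcal E_c)\le nD$, which holds because distinct rows of $A$ are independent. In all other events, round the last two items as well.

Now compare with ranks, at a cost of at most $2nD$ per column. The rank value of the displayed term is $n(2p_e-p_e^2)$. We obtain $\Delta\ge g_e/2-2mD$. Hence

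$$g_e\le2\Delta+16m\Delta/p_m^2\le\Delta/\theta .\qquad\blacksquare$$

The next lemma turns this information into a permutation. Its constant does not depend on $n$. The proof uses the familiar device of conditioning on a few random coordinates to remove correlations, as in [18].

**Lemma 8 (rigidity).** There is an absolute constant $c_0$ with the following property. Let $A,X$ each be uniform on $\mathbb F_2^n$. Let $0<p\le1/2$ and $\delta>0$. Suppose that, for independent $p$-random sets $S,S'$,

$$I(A_S;X_{S'})\ge(1-\delta)p^2n .$$

Then there are a random permutation $\pi$ and a random vector $b$, jointly distributed with $(A,X)$, such that

$$X_j=A_{\pi(j)}+b_j\ \text{ for all }j,\qquad H(\pi,b)\le c_0\delta^{1/64}n .$$

*Proof.* Put $\varepsilon=\delta^{1/8}$. We may assume that $\varepsilon$ is below a small absolute constant, since otherwise the identity permutation works. All implied constants are absolute.

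*Step 1: pairwise information.* Now let $S$ be $s$-random and $S'$ be $t$-random. Put

$$O=(S,S',A_S,X_{S'}),\qquad F(s,t)=\tfrac1nI(A_S;X_{S'}).$$

The indices $i$ and $j$ refer to coordinates of $A$ and $X$ respectively, and $u,u'$ refer to coordinates of either. Let $H_u$ and $I_{uu'}$ denote entropy and mutual information under the conditional law given the observed value of $O$. Differentiating the polynomial $F$ gives

$$n(1-s)^2F_{ss}=\mathbb E\sum_{i\ne i'}I_{ii'},\qquad n(1-s)(1-t)F_{st}=\mathbb E\sum_{i,j}I_{ij},$$

and similarly for $F_{tt}$.

So $G=st-F$ is concave in each variable. It is nonnegative by (1). A nonnegative concave function on $[0,1]$ is everywhere at most $1/p$ times its value at $p$. Hence $0\le G\le G(p,p)/p^2\le\delta$ on $[0,1]^2$.

Draw $s,t$ independently from the symmetric triangular density on $[0,2\varepsilon]$. Integration by parts bounds each of $|\mathbb EG_{ss}|$, $|\mathbb EG_{tt}|$ and $|\mathbb EG_{st}|$ by $2\delta/\varepsilon^2$. Therefore

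$$\mathbb E\Big[\sum_{i\ne i'}I_{ii'}+\sum_{j\ne j'}I_{jj'}\Big]\le4\varepsilon^6n,\qquad\mathbb E\sum_{i,j}I_{ij}\ge(1-O(\varepsilon))n.\tag{6}$$

For each fixed $s,t\le2\varepsilon$, at most $4\varepsilon n$ bits are revealed on average. Thus

$$\mathbb E\sum_i(1-H_i)\le4\varepsilon n,\qquad\mathbb E\sum_j(1-H_j)\le4\varepsilon n.\tag{7}$$

*Step 2: removing nearly determined coordinates.* Call $u$ *dead* if $H_u\le\varepsilon$, and *live* otherwise. Fix $s$ and put $\Psi(t)=\mathbb E\sum_i\min(H_i,\varepsilon)$. Revealing $X_j$ never increases the expectation of $\min(H_i,\varepsilon)$. If $i$ is dead, it decreases that expectation by at least $I_{ij}$. So

$$-\Psi'(t)\ge\mathbb E\sum_{i\text{ dead}}\sum_jI_{ij}.$$

Since $\min(H_i,\varepsilon)\ge\varepsilon H_i$, (7) gives $\Psi(0)-\Psi(2\varepsilon)\le4\varepsilon^2n$. The density of $t$ is at most $1/\varepsilon$. So dead $i$ contribute at most $4\varepsilon n$ to the second expectation in (6). The same holds for dead $j$.

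From now on all sums run over live coordinates. Both bounds in (6) remain valid.

*Step 3: correlations.* Regard bits as signs $\pm1$. Let $\mu_u$ be the conditional means and $\rho_{uu'}$ the conditional correlation coefficients. We use the expansion

$$\varphi(y):=1-h\Big(\frac{1+y}2\Big)=\sum_{k\ge1}\frac{y^{2k}}{2k(2k-1)\ln2}.$$

The coefficients sum to $1$, and the first lies between $1/2$ and $3/4$. Hence $y^2/2\le\varphi(y)\le\frac34y^2+\frac14y^4$. By (7),

$$\mathbb E\sum_u\mu_u^2=O(\varepsilon)n,\qquad\mathbb E\sum_u|\mu_u|=O(\sqrt\varepsilon)n.\tag{8}$$

A live coordinate has variance at least $H_u^2>\varepsilon^2$. Pinsker's inequality therefore gives $\rho_{uu'}^2\le2I_{uu'}/\varepsilon^4$. By (6),

$$Q:=\sum_{i\ne i'}\rho_{ii'}^2+\sum_{j\ne j'}\rho_{jj'}^2\quad\text{satisfies}\quad\mathbb EQ\le8\varepsilon^2n .$$

Let $\hat A_i,\hat X_j$ be the standardized variables, viewed as unit vectors in $L^2$. For weights $\omega_i\in[0,1]$, apply Cauchy–Schwarz to $\sum_i\omega_i\hat A_i\otimes\hat A_i$ and $\sum_j\hat X_j\otimes\hat X_j$. This gives

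$$\sum_{i,j}\omega_i\rho_{ij}^2\le\Big(\sum_i\omega_i^2+Q\Big)^{1/2}(n+Q)^{1/2}.\tag{9}$$

The same bound holds with the two sides exchanged.

We also claim that

$$I_{ij}\le\tfrac34\rho_{ij}^2+\tfrac14\rho_{ij}^4+O\Big(\rho_{ij}^2\big(\sqrt{|\mu_i|}+\sqrt{|\mu_j|}\big)\Big).\tag{10}$$

The joint law of the pair has density $1+\rho_{ij}\hat A_i\hat X_j$ relative to the product of its marginals. Taking expectations under that product,

$$I_{ij}=\rho_{ij}^2\,\mathbb E_\otimes\big[\hat A_i^2\hat X_j^2\,\psi(\rho_{ij}\hat A_i\hat X_j)\big],\qquad\psi(z)=\frac{(1+z)\ln(1+z)-z}{z^2\ln2}.$$

The function $\psi$ is bounded and $\frac12$-Hölder on $[-1,\infty)$. If either mean exceeds $1/2$ in absolute value, boundedness gives (10). Otherwise, the values and probabilities of the standardized variables differ from $\pm1$ and $1/2$ by $O(|\mu_i|+|\mu_j|)$. For zero means the expression equals $\varphi(\rho_{ij})$. Hölder continuity now gives (10).

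*Step 4: the matching.* Sum (10) over $i,j$ and take expectations. By (8) and (9) with weights $\sqrt{|\mu_u|}$, the error terms total $O(\varepsilon^{1/4})n$. With unit weights, (9) gives $\mathbb E\sum\rho_{ij}^2\le(1+8\varepsilon^2)n$. Comparing with (6), we obtain

$$\mathbb E\sum_{i,j}\rho_{ij}^4\ge(1-O(\varepsilon^{1/4}))n,\qquad\mathbb E\sum_{i,j}\rho_{ij}^2(1-\rho_{ij}^2)=O(\varepsilon^{1/4})n .$$

Call $(i,j)$ *strong* if $\rho_{ij}^2\ge0.9$. It follows that the expected sum of $\rho_{ij}^2$ over strong pairs is at least $(1-O(\varepsilon^{1/4}))n$.

Call a coordinate *crowded* if it has absolute correlation at least $0.8$ with another live coordinate on its own side. There are at most $2Q$ crowded coordinates. By (9), pairs containing one contribute $O(\varepsilon)n$ to $\mathbb E\sum\rho_{ij}^2$. Discard these pairs.

If two strong pairs share an endpoint, the triangle inequality for angles shows that their other endpoints have absolute correlation at least $2(0.9)-1=0.8$. Those endpoints would be crowded. So the remaining strong pairs form a matching. For a matched pair,

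$$|\mathbb E[A_iX_j\mid O]|\ge\rho_{ij}^2-2\mu_i^2-2\mu_j^2 .$$

Extend the matching to a permutation $\pi$ determined by $O$. Predict $X_j$ by $\pm A_{\pi(j)}$, choosing the better sign given $O$. By (8), the expected number of errors is $O(\varepsilon^{1/4})n$. So the error vector has entropy $O(\varepsilon^{1/8})n$. Also $H(O)\le2nh(2\varepsilon)+4\varepsilon n$. The error vector and $O$ together determine $(\pi,b)$, and $\varepsilon^{1/8}=\delta^{1/64}$. ∎

## 6. Proof of Theorem 4

Apply Theorem A, Lemma 5 and the construction of Section 4. Take $c_0$ to be a fixed integer. Put $\eta_1=\lambda/(8m\bar u^2)$. Compute a rational $\eta\in(0,\eta_1]$ so small that

$$\zeta:=mc_0(\eta\bar u/\theta^2)^{1/64}\le\eta_1\lambda/8 .$$

We claim that every coupling satisfies

$$\Lambda_\eta(A,X)/n\ge h_0+\eta(u_0-v-\lambda/4).\tag{11}$$

If $\Delta>\eta\bar u$, this follows from $\Lambda_\eta\ge\Lambda_0$ and $u_0-v\le\bar u$.

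Otherwise, Lemma 7 gives $g_e/p_e^2\le\eta\bar u/\theta^2$ for each wire. Apply Lemma 8 to every wire. We obtain $\Pi=(\pi_e,b_e)_e$ with $H(\Pi)\le\zeta n$ and

$$X_{e,j}=A_{e,\pi_e(j)}+b_{e,j}.$$

We take $(A,X,\Pi)$ independent of the channel's patterns.

Given $\Pi$ and the patterns, the output of $T_{\eta_1}$ is an affine function of $A$. Its linear part is that of the permutation coupling $\pi$. The entropy of an affine image of $A$ is at least the rank of the map minus the entropy deficit of $A$. The average deficit is $mn-H(A|\Pi)\le\zeta n$. So Lemma 6 gives

$$\Lambda_{\eta_1}(A,X)/n\ge h_0+\eta_1(u_0-v)-m\bar u^2\eta_1^2-\zeta\ge h_0+\eta_1(u_0-v-\lambda/4).$$

The channel $T_\eta$ is obtained from $T_{\eta_1}$ by keeping each revealed probe item with probability $\eta/\eta_1$. By (1),

$$\Lambda_\eta\ge\Big(1-\frac\eta{\eta_1}\Big)\Lambda_0+\frac\eta{\eta_1}\Lambda_{\eta_1}.$$

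Since $\Lambda_0\ge nh_0$, this proves (11).

Take $T=T_\eta$ and

$$\ell=h_0+\eta(u_0-v_0-1+\lambda/2).$$

Since $v\le v_0+1$, we have $\ell\le h_0+2\eta\bar u\le1/2$. Choose a positive rational $\Gamma\le\eta\lambda/8$ with $2mh(\sqrt\Gamma)\le\eta\lambda/8$.

If $\mathcal M$ halts, some $\pi$ has score at least $v_0+1-\lambda/4$. Lemma 6 gives $\Lambda(\pi)/n\le\ell-\eta\lambda/4\le\ell-\Gamma$.

If $\mathcal M$ does not halt, then $v\le v_0+1-\lambda$. By (11), every coupling has $\Lambda/n\ge\ell+\eta\lambda/4$. Now suppose only that $H(A),H(X)\ge n(m-\Gamma)$. By Marton's inequality, each array can be made uniform by adding a random array of expected weight at most $mn\sqrt\Gamma$. This changes the leakage by at most the entropy of the two added arrays, which is at most $2mnh(\sqrt\Gamma)$. Hence

$$\Lambda(A,X)/n\ge\ell+\eta\lambda/8\ge\ell+\Gamma .\qquad\blacksquare$$

## 7. The wiretap channel

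Take $T,\ell,\Gamma$ from Theorem 4. Choose a rational $\beta\in(0,1/2)$ and an integer $k\ge1$ such that

$$h(\beta)\le\frac\Gamma4,\qquad\beta m\le\frac\Gamma4,\qquad\nu:=\frac{m-\ell}k\le\frac\Gamma4 .$$

Alice's input is a triple $(V,X,B)\in\mathbb F_2^m\times\mathbb F_2^m\times\mathbb F_2^k$. The channel independently draws a uniform pad $N\in\mathbb F_2^m$ and a bit $J\sim\operatorname{Bern}(\beta)$. Put $A=V+N$. The outputs are

$$Y=(X,B,N,J,JV),\qquad Z=\big(T(A,X),\tilde B\big).$$

Here $\tilde B$ equals $B$ with probability $\nu$ and is erased otherwise, independently of everything else. Bob's capacity is $C=m+k+\beta m$.

The pad makes $A$ uniform. The occasional disclosure of $V$ prevents Alice from using private randomness there without losing rate. The word $B$ adjusts the total leakage so that the threshold for secrecy at full rate is $\ell$.

### 7.1 Converse when $\mathcal M$ does not halt

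Put $\gamma=\beta\Gamma/12$. By Fano's inequality, reliable codes of any fixed rate above $C-\gamma$ eventually satisfy $I(M;Y^n)\ge n(C-\gamma)$. Consider any such code, possibly with a stochastic encoder.

The pair $(N_t,J_t)$ is independent of the message, the past and the current input. Therefore

$$H(Y^n)\le H(X^n,B^n)+n\big(m+h(\beta)+\beta m\big)$$

and

$$\begin{aligned}H(Y^n|M)&\ge n\big(m+h(\beta)\big)+\beta\sum_tH(V_t|X_t,B_t,M,Y^{t-1})\\&\ge n\big(m+h(\beta)\big)+\beta H(V^n|M,Y^n).\end{aligned}$$

Together with $I(M;Y^n)\ge n(C-\gamma)$, these give

$$\begin{aligned}H(X^n,B^n)&\ge n(m+k-\gamma),\\H(Y^n|M)&\le n\big(m+h(\beta)+\gamma\big),\\H(V^n|M,Y^n)&\le n\gamma/\beta .\end{aligned}\tag{12}$$

The array $A^n$ is exactly uniform, and $H(X^n)\ge n(m-\Gamma)$. Eve's erasure patterns are never fed back, so they are independent of $(A^n,X^n,B^n)$. Thus Theorem 4 applies. Using (1), (12) and $\Lambda\le n$,

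$$\begin{aligned}I(A^n,X^n,B^n;Z^n)&\ge(1-\nu)\Lambda(A^n,X^n)+\nu H(B^n)\\&\ge n(\ell+\Gamma-\nu+\nu k-\gamma)\\&=n(m+\Gamma-\nu-\gamma).\end{aligned}$$

On the other hand, $(A^n,X^n,B^n)$ is a function of $(Y^n,V^n)$. So the left side is at most

$$I(M;Z^n)+H(Y^n|M)+H(V^n|M,Y^n).$$

By (12),

$$\tfrac1nI(M;Z^n)\ge\Gamma-\nu-h(\beta)-3\gamma/\beta\ge\Gamma/4 .$$

Even weak secrecy fails. Hence $C_{\rm sf}\le C-\gamma$.

### 7.2 Achievability when $\mathcal M$ halts

The scheme combines the key chaining of [4] with retransmission, whose value for secrecy was shown in [7]. Fix $0<R<C$, and fix $\pi$ of length $n$ with $\Lambda(\pi)\le n(\ell-\Gamma)$. Below, *negligible* means exponentially small in $L$.

**One frame.** A frame has $L$ channel uses, divided into blocks of length $n$. It carries a string $U$ of $\lfloor LR\rfloor$ bits, extended by zeros as needed.

* Alice fills each $V_t$ and $B_t$ with the next unread bits of $U$, except that $V_t=0$ in the last block.
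* In the first block she sets $X=0$.
* In each later block she sets $X_{e,j}$ equal to the bit $A_{e,\pi_e(j)}$ of the previous block, which she knows by feedback. However, if $J=1$ at that earlier time, she puts the next unread bit of $U$ in this position instead.

Bob recovers every $V_t$, either directly or from $N_t$ and the next block's $X$. The number of bits carried is

$$Lk+(L-n)m+m\sum_{t\le L-n}J_t .$$

By Hoeffding's inequality, Bob obtains all of $U$ except with negligible probability.

**The key.** Suppose $U$ is uniform. Condition on $J^L$ and on Eve's patterns. Her observation is then a linear function of the uniform vector $(U,N^L)$. We bound its rank.

Group the $a$-items of each block with the $x$-items of the next block. Without the substitutions, the ranks of these groups, as forms in $A$, are bounded i.i.d. variables with mean $\Lambda(\pi)$. The substitutions add at most $m\sum_tJ_t$ to the total rank. The two ends of the frame add at most $2mn$. Each revealed $B_t$ adds at most $k$. So, except with negligible probability, the rank is at most

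$$L(\ell-\Gamma+\beta m+\nu k+\Gamma/4)\le L(m-\Gamma/2).$$

In that event, $(U,N^L)$ is conditionally uniform on an affine space of dimension at least $\lfloor LR\rfloor+L\Gamma/2$. A random linear map to $\lfloor LR\rfloor$ bits is onto when restricted to that space, except with probability at most $2^{-L\Gamma/2}$. By averaging, some fixed map gives a key $K$ such that $(K,Z^L)$ is negligibly far, in total variation, from having $K$ uniform and independent of $Z^L$. Both Alice and Bob can compute $K$.

An initial key $K_0$ is obtained in the same way by sending zeros for $\lceil2LC\rceil$ uses. The pads supply $m\ge2$ bits per use, while Eve's rank is at most $3/4$ per use except with negligible probability.

**Chaining.** Split the message into $M_1,\dots,M_L$, each of $\lfloor LR\rfloor$ bits. In frame $i$, send $U_i=M_i+K_{i-1}$ and extract $K_i$. Let $Z_{(i)}$ be Eve's output in that frame, and $Z_{(0)}$ her output in the initial phase.

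The $M_i$ are independent and uniform. So the $U_i$ are uniform, and the triples $(U_i,K_i,Z_{(i)})$ are independent of one another and of $(K_0,Z_{(0)})$.

Write $M_i=U_i+K_{i-1}$. Replacing $K_0$ by an independent uniform key changes the joint law of the messages and Eve's outputs negligibly. It makes $M_1$ independent of the other messages and of all Eve's outputs. After this replacement, frame 1 enters those remaining variables only through $(K_1,Z_{(1)})$. So we can repeat the step with $K_1,K_2,\dots$.

Thus the message and Eve's entire output are negligibly far from independent. The message has $O(L^2)$ bits, so their mutual information tends to zero. The error probability also tends to zero, and the rate tends to $R$. The encoder is deterministic. Hence $C_{\rm sf}=C$.

### 7.3 Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Let $W$ consist of $d=\lceil g/\gamma\rceil$ parallel copies of the channel above, so that $C(W)=dC$. If $\mathcal M$ halts, run $d$ independent codes. Conversely, any code for $W$ can be run on one copy using $d$ times as many channel uses. So if $\mathcal M$ does not halt, then $C_{\rm sf}(W)\le d(C-\gamma)\le C(W)-g$. ∎

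*Proof of Theorem 2.* Identify Eve's alphabet in $W$ with a cyclic group. Let $S_1$ be constant and $S_2$ uniform on that group. Put

$$Y_1=Y,\qquad Y_2=Z+S_2 .$$

Use Hamming distortions with both thresholds equal to $1$, so that the sensing constraints always hold.

The sequence $Y_2^n$ is uniform and independent of the messages and of the noise of $W$. Eve's observation is equivalent to $(Z^n,Y_2^n)$. The deterministic codes of Section 7.2 ignore $Y_2^n$, so they remain secure.

Conversely, any ISAC code gives a code for $W$ with no larger error or leakage. Alice simply generates $Y_2^n$, and the non-secret message if there is one, from her private randomness. So both alternatives of Theorem 1 carry over. ∎

## 8. Interference channels: proof of Theorem 3

Let $T_+(a,x;u)$ be the channel $T$, modified by adding a separate input bit $u_\iota$ to each item $\iota$ before erasure. In both constructions the last transmitter controls $u$, and the last receiver sees $T_+(A,X;u)$. The arrays $A,X$ are independent of that transmitter's message and of the patterns.

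Given the patterns, the last receiver's output has entropy at most $n\bar r$. Given also its message and its encoder's randomness, the output is in bijection with the output of $T$ on $(A,X)$. This remains true when that transmitter has feedback. Fano's inequality gives

$$nR_{\rm last}\le n\bar r-\Lambda(A,X)+o(n).\tag{13}$$

If $(A,X)$ consists of independent copies of a length-$n$ permutation coupling, the last user sees a channel that is memoryless from copy to copy. Uniform random coding then achieves $\bar r-\Lambda(\pi)/n$. Put $r_*=\max\{\bar r-\ell,0\}$.

**(a)** Users 1 and 2 send $(A',X')$ and $(A'',X'')$. Receiver 1 sees $A'$, and receiver 2 sees $X''$. Put $A=A'+A''$ and $X=X'+X''$.

If $\mathcal M$ halts, both users send uniform words of the linear code defined by the good permutation coupling. Their sum is again uniform on this code. So $(m,m,r_*)$ is achievable.

Suppose $\mathcal M$ does not halt and $R_1,R_2>m-\Gamma$. For long reliable codes, independence of the users gives $H(A)\ge H(A')\ge n(m-\Gamma)$ and $H(X)\ge H(X'')\ge n(m-\Gamma)$. Theorem 4 and (13) give $R_3\le r_*-\Gamma$.

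**(b)** User 1 sends $(V,X)$. Receiver 1 sees $(X,N)$, where $N$ is a fresh uniform pad. Put $A=V+N$.

If $\mathcal M$ halts, user 1 puts its data in $V$ and sends the permuted $A$ of each block as the next block's $X$. User 2 groups items across blocks as in Section 7.2. So $(m,r_*)$ is achievable.

Suppose $\mathcal M$ does not halt. The array $A$ is always uniform, and $R_1>m-\Gamma$ forces $H(X)\ge n(m-\Gamma)$ for long reliable codes. Theorem 4 and (13) give $R_2\le r_*-\Gamma$.

In each case, a computable point lies in the capacity region if $\mathcal M$ halts, and is at distance at least $\Gamma$ from the region otherwise. An approximation algorithm would therefore decide the halting problem. ∎

## 9. Scope

The alphabets grow with $\mathcal M$. The theorems therefore do not exclude formulas for a fixed small alphabet, nor do they exhibit a single channel whose capacity is an uncomputable real number. They also do not exclude non-effective descriptions with unbounded auxiliary variables, such as the first-order characterizations in [14].

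Theorem 2 uses the fact that, in the model of [1], Eve's state is not fed back to Alice. We do not settle the case in which Alice learns everything Eve observes, nor the two-user interference channel without feedback.
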